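\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}
\usepackage{hyperref}

\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Lo}{\mathrm{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dn}{\!\downarrow\!}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Homotopy theory of finite monoids and the Sullivan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
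We resolve an arbitrary finite monoid, or finite category, by its subgroups and use this to prove the Sullivan conjecture for its classifying space. In particular, maps from the classifying space of a finite $p$-group are classified by homomorphisms. We deduce Quillen's $F$-isomorphism theorem for finite monoids, two dichotomies for their derived localizations, and that the classifying space of a finite monoid is either aspherical or has infinitely many non-zero homotopy groups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies the homotopy types that can be described by a finite multiplication table. Every connected space is weakly equivalent to the classifying space $BM$ of a discrete monoid \cite{McDuff}. Chuang, Holstein and Lazarev \cite{CHL} promoted this to an equivalence of homotopy theories, with weak equivalences of monoids detected by derived localization, and proposed it as a tool for computation. However, their monoids are very large and maps between them are represented by zig-zags. One would like to know which spaces have a finite model, and what can be read off from such a model. Ben-Bassat \cite{BB} has recently proved Fiedorowicz's conjecture \cite{Fied} that every finite simply connected complex has one. The classifying space of a finite monoid need not be finite-dimensional, though, even rationally and even when all its subgroups are trivial. Our results apply to all of these spaces.

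Let $C$ be a finite category in which idempotents split, for example the idempotent completion $\overline M$ of a finite monoid $M$. For a finite group $P$ let $\Fun(P,C)$ be the category of objects of $C$ with a $P$-action. We construct a finite category $D$ and a faithful functor $D\to C$ which induces a homotopy equivalence $B\Fun(P,D)\to B\Fun(P,C)$ for every $P$, and such that every strongly connected component of $D$ deforms onto a group.

This resolution leads to the following results, in which $M$ is any finite monoid.
\begin{enumerate}
\item $BM$ has a finite open cover whose members factor, up to homotopy, through classifying spaces of subgroups of $M$. If these are trivial, $BM$ has finite Lusternik--Schnirelmann category. None of $\mathbb{CP}^\infty$, $\Omega S^3$ or $BG$, for $G$ a compact Lie group of positive dimension, has a finite model. See Corollaries \ref{cor-cover} and \ref{cor-nil}.
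\item Over any field, the homology of the derived localization $\Lo_Mk[M]$ is either concentrated in degree zero or unbounded. Over $\Q$ it grows either polynomially or exponentially. See Corollaries \ref{cor-gap} and \ref{cor-growth}.
\item Up to $F$-isomorphism, $H^*(BM;\F_p)$ is the limit of the cohomology rings of the elementary abelian $p$-groups mapping to $M$. See Corollary \ref{cor-quillen}.
\item Either $BM$ is the classifying space of a finite group, or it has infinitely many non-zero homotopy groups. See Corollary \ref{cor-serre}.
\end{enumerate}

Special cases of these statements are known. For groups, (3) is Quillen's theorem \cite{Quillen71}. Xu extended it to transporter categories \cite{Xu14} and showed that the cohomology of a finite category need not be finitely generated modulo nilpotents \cite{Xu08}. For finite simply connected complexes, (4) goes back to Serre \cite{Serre} and the rational dichotomy in (2) is due to F\'elix, Halperin and Thomas \cite{FHT}. For regular monoids the rational cohomology is bounded \cite{Nico}, which already excludes the spaces listed in (1).

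Our main result, from which (3) and (4) are deduced, is the Sullivan conjecture for finite categories. We prove in Theorem \ref{thm-main} that for every finite $p$-group $P$ the natural map
\[
\big(B\Fun(P,C)\big)^\wedge_p\longrightarrow \Map\big(BP,(BC)^\wedge_p\big)
\]
is a weak equivalence, and more generally that the same holds for the homotopy fixed points of any action of $P$ on $C$. For a finite monoid this has a consequence involving no completions. Every map $BP\to BM$ is homotopic to one induced by a semigroup homomorphism $\rho\colon P\to M$, and the homotopy relation is generated by declaring $\rho\sim\rho'$ whenever some $m\in M$ satisfies $m\rho(g)=\rho'(g)m$ for all $g\in P$. See Corollary \ref{cor-classes}.

When $C$ is a poset, the theorem is the Sullivan conjecture for finite complexes, proved by Miller, Carlsson and Lannes \cite{Miller,Carlsson,Lannes}. When $C$ is a group it goes back to Dwyer and Zabrodsky \cite{DZ}, and Broto, Levi and Oliver \cite[\S4]{BLO} treated linking systems. These cases rest on a finite-dimensional decomposition, or on a bound for higher limits over an indexing category. We are not aware of an earlier result covering arbitrary non-invertible endomorphisms, where no such bound exists. We use Lannes's theory as an input and replace the bound by an induction on cohomological degree that runs over all finite categories at once. This is possible because the resolution builds $BC$ from groups and from further finite categories, and the latter enter only after a suspension.

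\subsection{Notation}
A category is \emph{finite} if it has finitely many morphisms. Monoids and groups are regarded as categories with one object. We write $BC$ for the nerve of $C$ and also for its realization, and $H^*(C)$ for $H^*(BC)$. Throughout, $p$ is a prime and $V$ is an elementary abelian $p$-group. Cohomology has coefficients in $\F_p$ unless stated otherwise. The Bousfield--Kan $p$-completion of $X$ is denoted by $X^\wedge$, and $[X,Y]$ is the set of unbased homotopy classes of maps.

\section{Background}

\subsection{Finite categories}\label{sect-finite}
A category is \emph{Karoubian} if its idempotents split. The idempotent completion $\overline C$ of a finite category $C$ is finite. The map $BC\to B\overline C$ is a homotopy equivalence by Quillen's Theorem A \cite{Quillen73}, since each comma category is a retract of one with a terminal object. By a \emph{subgroup} of $C$ we mean a subgroup of the automorphism group of an object of $\overline C$, and $C$ is \emph{aperiodic} if all its subgroups are trivial.

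For a monoid $M$ the objects of $\overline M$ are the idempotents of $M$, and $\Hom(e,f)=fMe$. So the subgroups of $M$ are the subsemigroups that are groups. The objects of $\Fun(P,\overline M)$ are the semigroup homomorphisms $P\to M$, and a morphism $\rho\to\rho'$ is an element $m\in\rho'(1)M\rho(1)$ with $m\rho(g)=\rho'(g)m$ for all $g$.

Following Schwede \cite{Schwede}, we call $D\to C$ a \emph{global equivalence} if $B\Fun(P,D)\to B\Fun(P,C)$ is a homotopy equivalence for every finite group $P$. A functor with an adjoint is a global equivalence.

Suppose $C$ is finite and connected and $\pi=\pi_1(BC)$ is finite. Then the universal cover of $BC$ is $B\widetilde C$ for a finite category $\widetilde C$ with a free action of $\pi$. It is Karoubian if $C$ is, and the homotopy groups of $B\widetilde C$ are finitely generated. This applies to every finite monoid $M$: its image in $\pi_1(BM)$ is a finite generating submonoid, hence the whole group.

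\subsection{Derived localization}\label{sect-derloc}
For a field $k$, the derived localization $\Lo_Mk[M]$ is the dg algebra obtained by inverting all elements of $M$ in a homotopy invariant way. It is quasi-isomorphic to the algebra of chains on $\Omega BM$, by \cite[Theorem 10.1]{BCL} and \cite{DK}; see the proof of \cite[Corollary 4.2]{CHL}. If $M$ is finite and $X$ is the universal cover of $BM$, we therefore have an isomorphism of graded vector spaces
\begin{equation}\label{eq-loop}
H_*(\Lo_Mk[M])\cong k[\pi_1BM]\otimes H_*(\Omega X;k).
\end{equation}

\subsection{Completion and homotopy fixed points}\label{sect-completion}
We use the following properties of $p$-completion \cite[Chapters I, II and VI]{BK}. It takes values in Kan complexes and sends surjections to fibrations. Up to homotopy it commutes with disjoint unions and finite products. It preserves a homotopy fibre sequence of connected spaces if the fundamental group of the base acts nilpotently on each mod $p$ homology group of the fibre. If $X$ is simply connected of finite type, then $\pi_i(X^\wedge)=\pi_i(X)\otimes\Z_p$. Finally there are natural and associative maps $K\times X^\wedge\to(K\times X)^\wedge$, induced by the maps $K\times\F_p[X]\to\F_p[K\times X]$.

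Let $\E P$ be the contractible groupoid with set of objects $P$, and let $EP$ be its nerve. If $P$ acts on a Kan complex $X$ we put $X^{hP}=\Map(EP,X)^P$. If $P$ acts on a category $C$ we put $C^{hP}=\Fun(\E P,C)^P$. This is finite and Karoubian if $C$ is, since a splitting chosen at one object of $\E P$ can be transported along the free action. Evaluation gives an equivariant map
\[
EP\times B(C^{hP})^\wedge\to\big(EP\times B(C^{hP})\big)^\wedge\to BC^\wedge,
\]
and hence a natural map
\[
\theta\colon B(C^{hP})^\wedge\longrightarrow(BC^\wedge)^{hP}.
\]
For the trivial action this is a map $B\Fun(P,C)^\wedge\to\Map(BP,BC^\wedge)$. Replacing $\E P$ by another finite contractible groupoid with a free $P$-action changes both sides by compatible homotopy equivalences.

\subsection{Lannes's functor}\label{sect-lannes}
The functor $T_V$ is left adjoint to $H^*(V)\otimes-$, both on unstable modules and on unstable algebras over the Steenrod algebra. For a finite category $C$, the evaluation functor $V\times\Fun(V,C)\to C$ thus induces a natural map
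\[
\ell_C\colon T_VH^*(C)\longrightarrow H^*(\Fun(V,C)).
\]
We need three results of Lannes \cite{Lannes}; see also \cite{Schwartz}.
\begin{enumerate}
\item[(L1)] $T_V$ is exact and commutes with suspension \cite[\S2]{Lannes}.
\item[(L2)] $\ell_H$ is an isomorphism for every finite group $H$ \cite[\S3.4]{Lannes}. Here $B\Fun(V,H)$ is the disjoint union, over conjugacy classes of homomorphisms $V\to H$, of the classifying spaces of their centralizers.
\item[(L3)] Let $X$ and $Y$ have degreewise finite mod $p$ cohomology, and let $BV\times X\to Y$ be a map inducing an isomorphism $T_VH^*(Y)\to H^*(X)$. Then $X^\wedge\to\Map(BV,Y^\wedge)$ is a weak equivalence \cite[Th\'eor\`eme 3.3.2]{Lannes}.
\end{enumerate}

\section{Resolution and gluing}

Say that two objects of a category lie in the same \emph{stratum} if there are morphisms between them in both directions. We regard strata as full subcategories. A retract of an object lies in the stratum of that object. If a composite $x\to y\to x'$ has both ends in one stratum, then $y$ lies in it too.

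\begin{lemma}\label{lem-minimal}
Every stratum $\cS$ of a finite Karoubian category contains an object $z$ such that $\End(z)$ is a group. Every morphism from $z$ to an object of $\cS$ is a split monomorphism.
\end{lemma}
\begin{proof}
Choose $z\in\cS$ with $|\End(z)|$ minimal. An idempotent $e\neq1$ of $z$ would split through an object of $\cS$ whose endomorphism monoid is $e\End(z)e$, which is smaller. So the finite monoid $\End(z)$ has only one idempotent and is a group. Given $s\colon z\to d$ in $\cS$ there is some $r\colon d\to z$, and $rs$ is invertible.
\end{proof}

We call a stratum $\cS$ \emph{principal} if it contains an object $z$ such that $H=\End(z)$ is a group acting simply transitively on $\Hom(z,d)$ for every $d\in\cS$. Choosing an element in each of these sets defines a right adjoint to the inclusion $H\to\cS$. So this inclusion is a global equivalence.

The next construction moves a stratum closer to being principal. Its use of the action on subsets is reminiscent of the holonomy decomposition of a finite semigroup \cite{Eilenberg}.

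Let $D$ be a finite Karoubian category, $\cS$ a stratum and $z\in\cS$ an object as in Lemma \ref{lem-minimal}. For $d\in\cS$ put
\[
X(d)=\Hom(z,d)/\Aut(z).
\]
This is a functor from $\cS$ to non-empty finite sets. The \emph{blow-up} $D'$ of $D$ along $\cS$ has as objects the objects of $D$ outside $\cS$, together with the pairs $(d,S)$ where $d\in\cS$ and $\emptyset\neq S\subseteq X(d)$. Its morphisms are the morphisms between the underlying objects of $D$, subject to one condition: a morphism $f\colon(d,S)\to(d',S')$ between two pairs must satisfy $f(S)\supseteq S'$. Morphisms compose, because a composite with both ends over $\cS$ has its middle object over $\cS$. There is an evident faithful functor $q\colon D'\to D$.

\begin{proposition}\label{prop-blowup}
The category $D'$ is finite and Karoubian, and $q$ is a global equivalence. The strata of $D'$ are:
\begin{enumerate}
\item the strata of $D$ other than $\cS$;
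\item one principal stratum, consisting of the pairs $(d,S)$ with $|S|=1$;
\item strata consisting of pairs $(d,S)$ for which $z$ is a proper retract of $d$.
\end{enumerate}
\end{proposition}
\begin{proof}
Idempotents of objects outside $\cS$ split as they do in $D$. Let $e$ be an idempotent of $(d,S)$. Then $e(S)\supseteq S$, so $e(S)=S$. Split $e=ir$ in $D$ with $r\colon d\to d'$. Then $r$ and $i$ are morphisms between $(d,S)$ and $(d',r(S))$, and they split $e$ in $D'$.

Let $P$ be a finite group. We apply Theorem A to $q_*\colon\Fun(P,D')\to\Fun(P,D)$. An object of $\Fun(P,D')$ over $\cS$ is an object $d\in\cS$ with a $P$-action, together with a non-empty $P$-invariant subset of $X(d)$. Fix $y\in\Fun(P,D)$ with underlying object $d$. If $d\notin\cS$, then $y$ has a unique lift, which is terminal in $q_*\dn y$.

Suppose $d\in\cS$. Let $Q$ be the poset of non-empty $P$-invariant subsets of $X(d)$, ordered by reverse inclusion. It has the initial object $X(d)$, and $T\mapsto((y,T),\mathrm{id})$ embeds it fully in $q_*\dn y$. Consider an object $(x,f\colon q_*x\to y)$ of the comma category. There is at most one morphism from $(x,f)$ to $((y,T),\mathrm{id})$, namely $f$. If $x$ does not lie over $\cS$ it exists for all $T$. If $x$ carries the subset $S$, it exists exactly when $f(S)\supseteq T$. So the embedding has a left adjoint, which sends $(x,f)$ to $X(d)$ in the first case and to $f(S)$ in the second. Hence $q_*\dn y$ is contractible.

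It remains to describe the strata. Each of them maps into a stratum of $D$, and $q$ is an isomorphism over the complement of $\cS$. The number $|S|$ cannot increase along a morphism, so it is constant on each stratum over $\cS$. Put $\tilde z=(z,X(z))$ and note that $X(z)$ is a point. The morphisms $\tilde z\to(d,\{[s]\})$ form the orbit $s\Aut(z)$, which is free as $s$ is a monomorphism. A retraction of $s$ is a morphism in the other direction. This gives (2). If $|S|\geq2$ then $d$ is not isomorphic to $z$, so $z$ is a proper retract of $d$ by Lemma \ref{lem-minimal}.
\end{proof}

\begin{theorem}\label{thm-resolution}
For every finite Karoubian category $C$ there is a finite Karoubian category $D$, all of whose strata are principal, and a faithful global equivalence $q\colon D\to C$.
\end{theorem}
\begin{proof}
Let $q\colon D\to C$ be a faithful global equivalence from a finite Karoubian category, to begin with the identity. Define the weight of $d\in D$ to be $|\End_C(qd)|$. Suppose $z$ is a proper retract of $d$, with idempotent $e\neq1$. Then $q(e)\neq1$ and $\End_C(qz)\cong q(e)\End_C(qd)q(e)$, so $d$ has larger weight than $z$.

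If some stratum is not principal, let $\mu$ be the least weight of an object in such a stratum. Blow up, one after another, all non-principal strata containing an object of weight $\mu$. By Proposition \ref{prop-blowup} we obtain another faithful global equivalence to $C$, in whose source every object of a non-principal stratum has weight greater than $\mu$. Weights are bounded by the number of morphisms of $C$, so the process stops.
\end{proof}

We also need to know how strata are glued together. Suppose the objects of a category $D$ are partitioned into two full subcategories $D_0$ and $D_1$, with no morphisms from $D_1$ to $D_0$. The \emph{link} $L$ is the category whose objects are the morphisms $l\colon a\to b$ with $a\in D_0$ and $b\in D_1$, and whose morphisms are commutative squares. If $D$ is finite and Karoubian, so are $D_0$, $D_1$ and $L$.

Let $\Gamma$ be the Grothendieck construction on the diagram $D_0\leftarrow L\to D_1$. Thus $\Gamma$ contains $D_0$, $D_1$ and $L$ as disjoint full subcategories. Its only other morphisms go from an object $l\colon a\to b$ of $L$ to an object $a'\in D_0$ or $b'\in D_1$, and these are the morphisms $a\to a'$ or $b\to b'$ of $D$. Let $\Gamma_i$ be the full subcategory on $L$ and $D_i$. Then
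\[
B\Gamma=B\Gamma_0\cup B\Gamma_1,\qquad B\Gamma_0\cap B\Gamma_1=BL.
\]
Define $\Phi\colon\Gamma\to D$ to be the inclusion on $D_0$ and $D_1$ and the source functor on $L$. It sends a morphism $l\to a'$ to the corresponding morphism $a\to a'$, and the morphism $l\to b'$ given by $g\colon b\to b'$ to $gl$.

The following standard fact says that $BD$ is a double mapping cylinder.

\begin{lemma}\label{lem-gluing}
The functor $\Phi$ and the inclusions $D_i\to\Gamma_i$ are global equivalences.
\end{lemma}
\begin{proof}
The inclusions have left adjoints. The whole construction commutes with $\Fun(P,-)$, so for $\Phi$ it suffices to show that each comma category $d\dn\Phi$ is contractible. If $d\in D_1$ this category is $d\dn D_1$, which has an initial object. If $d\in D_0$ it is the Grothendieck construction on
\[
d\dn D_0\longleftarrow d\dn L\longrightarrow d\dn D_1,
\]
where the objects of $d\dn L$ are the chains $d\to a\to b$. The right-hand functor has the left adjoint $(d\to b)\mapsto(d=d\to b)$. So the homotopy pushout is equivalent to $B(d\dn D_0)$, which is contractible.
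\end{proof}

Links need not be simpler than the category they come from, so Theorem \ref{thm-resolution} does not build $BC$ from finitely many classifying spaces of groups. Indeed, no such description exists in general.

\begin{example}\label{ex-seven}
Let $A=\{1,n,0\}$ be the monoid with zero in which $n^2=0$. Let it act on the left of $I=\{\alpha,o\}$ and on the right of $J=\{\beta,o'\}$, with $n$ and $0$ acting as the constant maps to $o$ and $o'$. Put $K=I\times J$ and make $M=A\sqcup K$ a monoid by
\[
(i,j)(i',j')=(i,j'),\qquad a(i,j)=(ai,j),\qquad(i,j)a=(i,ja).
\]
This aperiodic monoid has seven elements. For $e=(o,o')$, the augmentations of the projective modules $\Z[Me]$ and $\Z[eM]$ have kernels $N$ and $N'$ of rank one, on which every element other than $1$ acts as zero. Dimension shifting gives $H_j(BM;\Z)\cong\Tor^{\Z[M]}_{j-2}(N',N)$ for $j\geq2$. The ideal $\Z[K]$ is idempotent and projective as a left module, so these groups can be computed over $\Z[M]/\Z[K]=\Z[A]\cong\Z\times\Z[n]/(n^2)$. Hence $H_j(BM;\Z)\cong\Z$ for every $j\geq2$.
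\end{example}

\section{Applications}

\subsection{Open covers and nilpotence}

\begin{corollary}\label{cor-cover}
Let $C$ be a finite category. There are subgroups $H_0,\dots,H_N$ of $C$ and an open cover $U_0,\dots,U_N$ of $BC$ such that each inclusion $U_i\to BC$ factors up to homotopy through $BH_i\to BC$. In particular, if $C$ is aperiodic then $BC$ has finite Lusternik--Schnirelmann category.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm-resolution} to $\overline C$. Number the strata $\cS_0,\dots,\cS_N$ of $D$ so that no morphism decreases the index. This defines a functor $D\to[N]$, and so a map $BD\to\Delta^N$. Let $U_i'$ be the preimage of the open star of the vertex $i$. Shrinking the barycentric coordinates of all vertices outside $\cS_i$ to zero deforms $U'_i$ onto $B\cS_i$. Moreover $B\cS_i\simeq BH_i$, where $H_i$ is the group of the principal stratum $\cS_i$. It is a subgroup of $C$ because $q$ is faithful. Now pull back the cover along a homotopy equivalence $BC\to BD$ inverse to $Bq$.
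\end{proof}

\begin{corollary}\label{cor-nil}
Let $C$ be a finite category and $k$ a commutative ring. The classes in $H^*(C;k)$ that vanish on every subgroup of $C$ form a nilpotent ideal. In particular the ideal $H^{>0}(C;\Q)$ is nilpotent.
\end{corollary}
\begin{proof}
Such a class lifts to $H^*(BC,U_i;k)$ for every $i$. A product of $N+1$ of them therefore lifts to $H^*(BC,U_0\cup\dots\cup U_N;k)=0$.
\end{proof}

The spaces $\mathbb{CP}^\infty$ and $\Omega S^3$, and the classifying space of any compact Lie group of positive dimension, have non-nilpotent rational classes of positive degree. So none of them is the classifying space of a finite category.

\subsection{Derived localization of finite monoids}

\begin{corollary}\label{cor-gap}
Let $M$ be a finite monoid and $k$ a field. Either $\Lo_Mk[M]$ is quasi-isomorphic to the group algebra $k[\pi_1BM]$, or its homology is non-zero in infinitely many degrees.
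\end{corollary}
\begin{proof}
Let $X$ be the universal cover of $BM$. It is the classifying space of a finite category, and $\Omega X$ is connected and of finite type. By \eqref{eq-loop} we must exclude that $H_*(\Omega X;k)$ is finite-dimensional and larger than $k$. Suppose it is.

We claim that the same then holds over $\Q$. If $k$ has characteristic $p$, universal coefficients show that $H_*(\Omega X;\Q)$ is finite-dimensional, with the same Euler characteristic as $H_*(\Omega X;\F_p)$. By Borel's theorem \cite{Borel}, the Hopf algebra $H^*(\Omega X;\F_p)$ is a tensor product of exterior algebras on odd classes and truncated polynomial algebras whose heights are powers of $p$. At least one factor occurs, so the Euler characteristic is divisible by $p$. It is therefore not $1$, which proves the claim.

Now $H_*(\Omega X;\Q)$ is the enveloping algebra of $\pi_*(\Omega X)\otimes\Q$, so this Lie algebra is non-zero and concentrated in odd degrees. The minimal Sullivan model of $X$ then has only even generators. Thus $H^*(X;\Q)$ is a non-trivial polynomial algebra, contradicting Corollary \ref{cor-nil}.
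\end{proof}

\begin{corollary}\label{cor-growth}
Let $M$ be a finite monoid and $X$ the universal cover of $BM$. Then the rationalization $X_\Q$ has finite Lusternik--Schnirelmann category. Consequently the numbers
\[
b_n=\sum_{i\leq n}\dim H_i(\Lo_M\Q[M])
\]
are either bounded above by a polynomial in $n$, or bounded below by $c^n$ for some $c>1$ and all large $n$.
\end{corollary}
\begin{proof}
Cover $X$ as in Corollary \ref{cor-cover}, where we may assume $N\geq1$. Every map from the classifying space of a finite group to $X_\Q$ is null-homotopic. So $X\to X_\Q$ is null-homotopic on each $U_i$ and lifts to the Ganea space $G_N(X_\Q)$. This space is simply connected and rational. The lift therefore extends to a homotopy section of $G_N(X_\Q)\to X_\Q$, and $X_\Q$ has category at most $N$.

For a simply connected space of finite type and finite rational category, either $\pi_*(X)\otimes\Q$ is finite-dimensional or $\sum_{i\leq n}\dim\pi_i(X)\otimes\Q$ grows exponentially \cite[\S33]{FHT}. The statement about $b_n$ follows from \eqref{eq-loop} and the Poincar\'e--Birkhoff--Witt theorem.
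\end{proof}

\section{An algebraic model for maps from classifying spaces}

We now come to the main theorem. The essential step is to compute Lannes's functor.

\begin{proposition}\label{prop-T}
For every finite Karoubian category $C$ the map $\ell_C\colon T_VH^*(C)\to H^*(\Fun(V,C))$ is an isomorphism.
\end{proposition}
\begin{proof}
Call a finite category $C$ \emph{$n$-good} if $\ell_C$ is bijective in degrees less than $n$ and injective in degree $n$. By naturality, this property is invariant under global equivalence. Every finite category is $(-1)$-good, since both sides vanish in negative degrees. By (L2), a principal stratum is $n$-good for all $n$.

Let $D$ be a finite category partitioned into $D_0$ and $D_1$ with link $L$, as in Lemma \ref{lem-gluing}. We claim:
\begin{center}
if $D_0$ and $D_1$ are $(n+1)$-good and $L$ is $n$-good, then $D$ is $(n+1)$-good.
\end{center}
Write $D_{01}=D_0\sqcup D_1$. By Lemma \ref{lem-gluing}, the Mayer--Vietoris sequence of $B\Gamma=B\Gamma_0\cup B\Gamma_1$ is an exact sequence of unstable modules
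\[
\Sigma H^*(D_{01})\to\Sigma H^*(L)\to H^*(D)\to H^*(D_{01})\to H^*(L).
\]
There is a corresponding sequence for $B\Fun(V,\Gamma)=B\Fun(V,\Gamma_0)\cup B\Fun(V,\Gamma_1)$, and the evaluation map $BV\times B\Fun(V,\Gamma)\to B\Gamma$ respects the two decompositions. By (L1) we obtain a map of exact sequences whose five components in degree $j$ are
\[
\ell_{D_{01}}^{\,j-1},\qquad\ell_L^{\,j-1},\qquad\ell_D^{\,j},\qquad\ell_{D_{01}}^{\,j},\qquad\ell_L^{\,j}.
\]
For $j\leq n+1$ the first is surjective and the second and fourth are injective, so $\ell_D^{\,j}$ is injective. For $j\leq n$ the second and fourth are surjective and the fifth is injective, so $\ell_D^{\,j}$ is surjective. This proves the claim.

Now assume that \emph{every} finite Karoubian category is $n$-good. We show, by induction on the number of strata, that a finite Karoubian category $D$ with principal strata is $(n+1)$-good. This is clear if there is at most one stratum. Otherwise let $D_0$ be a stratum receiving no morphism from any other, and let $D_1$ be its complement. Both are $(n+1)$-good by induction. The link is finite and Karoubian, so it is $n$-good by assumption, and the claim applies.

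By Theorem \ref{thm-resolution}, every finite Karoubian category is then $(n+1)$-good. Induction on $n$ completes the proof.
\end{proof}

\begin{theorem}\label{thm-main}
Let a finite $p$-group $P$ act on a finite Karoubian category $C$. Then
\[
\theta\colon B(C^{hP})^\wedge\longrightarrow(BC^\wedge)^{hP}
\]
is a weak equivalence. In particular $B\Fun(P,C)^\wedge\simeq\Map(BP,BC^\wedge)$.
\end{theorem}
\begin{proof}
Nerves of finite categories have degreewise finite cohomology. So if $P$ is elementary abelian and acts trivially, the theorem follows from Proposition \ref{prop-T} and (L3). We reduce to this case in two steps, along the lines of the familiar induction for mapping spaces \cite{DZ,BLO}.

First let $P=V=\Z/p$ act arbitrarily. Both sides decompose over the $V$-invariant connected components of $C$, so we may assume that $C$ is connected. The category $G=(\E V\times C)/V$ is finite and Karoubian, and $BG=EV\times_VBC$. The projection $G\to V$ gives a commutative square
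\[
\begin{CD}
B\Fun(V,G)^\wedge @>\theta>> \Map(BV,BG^\wedge)\\
@VVV @VVV\\
B\Fun(V,V)^\wedge @>\theta>> \Map(BV,BV^\wedge)
\end{CD}
\]
whose horizontal maps are weak equivalences by the case already treated. We compare the homotopy fibres over the identity of $V$.

The component of the identity in $\Fun(V,V)$ is the one-object category $V$. The objects over it are the sections $\sigma$ of $G\to V$, and the fibre is $C^{hV}$. As $V$ is abelian, each $\sigma(v)$ is a natural automorphism of $\sigma$ lying over $v$. Thus $(v,\alpha\colon\sigma\to\sigma')\mapsto\sigma'(v)\alpha$ identifies the preimage of this component with $V\times C^{hV}$. The homotopy fibre on the left is therefore $B(C^{hV})^\wedge$.

The map on the right is a fibration. Its fibre is the space of sections of the pullback of $BG^\wedge\to BV^\wedge$ to $BV$. The $p$-group $V$ acts nilpotently on each finite-dimensional space $H_i(BC;\F_p)$, so the natural map from $EV\times_VBC^\wedge$ to this pullback is a weak equivalence of fibrations over $BV$. The fibre on the right is therefore $(BC^\wedge)^{hV}$. Under these identifications the induced map of fibres is $\theta$, which is thus a weak equivalence.

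For general $P$ we use induction on the order. Choose a normal subgroup $Q$ of index $p$ and put $V=P/Q$. The category $C'=\Fun(\E P,C)^Q$ is finite and Karoubian and carries an action of $V$. By induction the $V$-equivariant map $BC'^\wedge\to\Map(EP,BC^\wedge)^Q$ is a weak equivalence of Kan complexes. Hence so are both maps in
\[
B(C'^{hV})^\wedge\longrightarrow(BC'^\wedge)^{hV}\longrightarrow\Map(EV\times EP,BC^\wedge)^P.
\]
Since $C'^{hV}=\Fun(\E V\times\E P,C)^P$, the composite is the map $\theta$ for $P$, formed with the contractible groupoid $\E V\times\E P$.
\end{proof}

\begin{remark}
Suppose $C$ has no subgroup of order $p$. Then $\Fun(P,\overline C)=\overline C$, so $\Map(BP,BC^\wedge)\simeq BC^\wedge$, exactly as for a finite complex. Also $T_VH^*(C)\cong H^*(C)$, which means that $H^*(C)$ is locally finite over the Steenrod algebra \cite[Theorem 6.2.1]{Schwartz}. Example \ref{ex-seven} shows that $BC$ can nevertheless have homology in all large degrees.

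Both hypotheses on $C$ in Theorem \ref{thm-main} are needed. It fails for an infinite poset with classifying space $B\Z/p$, and for the monoid obtained by adjoining a new identity to $\Z/p$.
\end{remark}

If the fundamental group is finite, the completions can be dropped at the level of homotopy classes.

\begin{corollary}\label{cor-classes}
Let $C$ be a connected finite Karoubian category with $\pi_1(BC)$ finite, and let $P$ be a finite $p$-group. Then $\pi_0\Fun(P,C)\to[BP,BC]$ is a bijection.

In particular, for a finite monoid $M$, the set $[BP,BM]$ is the set of semigroup homomorphisms $P\to M$ modulo the equivalence relation generated by $\rho\sim\rho'$ whenever some $m\in M$ satisfies $m\rho(g)=\rho'(g)m$ for all $g\in P$.
\end{corollary}
\begin{proof}
Put $\pi=\pi_1(BC)$ and let $X$ be a functorial Kan replacement of $B\widetilde C$. The category $C$ is equivalent to $(\E\pi\times\widetilde C)/\pi$, which is fibred over $\pi$. Sorting functors and maps according to their projections to $\pi$ gives compatible bijections
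\[
\pi_0\Fun(P,C)\cong\coprod_{[\phi]}\pi_0(\widetilde C^{hP})/Z(\phi),\qquad
[BP,BC]\cong\coprod_{[\phi]}\pi_0(X^{hP})/Z(\phi).
\]
Here $[\phi]$ runs over conjugacy classes of homomorphisms $P\to\pi$, the group $P$ acts through $\phi$, and $Z(\phi)$ is the centralizer. By Theorem \ref{thm-main} the composite
\[
\pi_0(\widetilde C^{hP})\to\pi_0(X^{hP})\to\pi_0\big((X^\wedge)^{hP}\big)
\]
is a bijection. So it suffices to show that the second map is one.

The space $X$ is simply connected of finite type. The homotopy fibre $F$ of $X\to X^\wedge$ is therefore connected and simple. Its homotopy groups are uniquely $p$-divisible, because the kernel and cokernel of $A\to A\otimes\Z_p$ are so for every finitely generated abelian group $A$. Each homotopy fibre of $X^{hP}\to(X^\wedge)^{hP}$ is the space of sections of a fibration over $BP$ with fibre $F$. As $H^j(P;\pi_iF)=0$ for all $j>0$ and any action, obstruction theory shows that this space is non-empty and connected.

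For the last statement take $C=\overline M$. If $m$ is as stated, then $m\rho(1)$ is a morphism $\rho\to\rho'$.
\end{proof}

Next we extend Quillen's theorem. Let $\mathcal A(C)$ be the category of pairs $(V,[\rho])$ with $[\rho]\in\pi_0\Fun(V,\overline C)$. Its morphisms are the homomorphisms $\phi\colon V\to V'$ with $\phi^*[\rho']=[\rho]$.

\begin{corollary}\label{cor-quillen}
For every finite category $C$, the restriction map
\[
H^*(C)\longrightarrow\lim_{(V,[\rho])\in\mathcal A(C)}H^*(V)
\]
is an $F$-isomorphism: its kernel is a nilpotent ideal, and every homogeneous element of the target has a $p^a$-th power in the image for some $a$.
\end{corollary}
\begin{proof}
A class in the kernel vanishes on the elementary abelian $p$-subgroups of every subgroup $H$ of $C$. In $H^*(H)$ the classes with this property form a nilpotent ideal \cite{Quillen71}. There are finitely many $H$, so the kernel is nilpotent by Corollary \ref{cor-nil}.

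For any unstable algebra $K$, consider the limit of the algebras $H^*(V)$ over all maps of unstable algebras $K\to H^*(V)$. Every homogeneous element of this limit has a $p^a$-th power in the image of $K$ \cite[Part II]{HLS}. For $K=H^*(C)$ these maps correspond to algebra maps $T_VK\to\F_p$. By Proposition \ref{prop-T} they correspond, naturally in $V$, to the elements of $\pi_0\Fun(V,\overline C)$. So the two limits agree.
\end{proof}

Finally we show that a finite monoid cannot model a finite Postnikov system unless it is aspherical. The idea of counting maps from elementary abelian groups to a Postnikov system is taken from Grodal \cite{Grodal}.

\begin{corollary}\label{cor-serre}
Let $M$ be a finite monoid, or more generally a connected finite category with finite fundamental group. Then either $BM$ is homotopy equivalent to the classifying space of a finite group, or $\pi_n(BM)\neq0$ for infinitely many $n$.
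\end{corollary}
\begin{proof}
The universal cover $X$ of $BM$ is equivalent to the classifying space of a finite Karoubian category, with $m$ morphisms say. If a $p$-group $P$ is generated by $r\geq1$ elements, then Corollary \ref{cor-classes} gives
\begin{equation}\label{eq-bound}
\big|[BP,X]\big|\leq m^r.
\end{equation}
Suppose that $X$ has a highest non-zero homotopy group $A=\pi_n(X)$, so $n\geq2$. Choose $p$ such that $A$ has a direct summand $\Z$ or $\Z/p^a$, and let $X'$ be the $(n-1)$st Postnikov section of $X$. The non-empty fibres of the map
\[
H^n(P;A)=[BP,K(A,n)]\longrightarrow[BP,X]
\]
are the orbits of $\pi_1\Map(BP,X')$, based at the constant map. The Postnikov tower of $X'$ bounds the order of this group, and we get
\begin{equation}\label{eq-lower}
\big|[BP,X]\big|\geq\big|H^n(P;A)\big|\Big/\prod_{j=2}^{n-1}\big|H^{j-1}(P;\pi_jX)\big|.
\end{equation}

Take $P=(\Z/p)^r$. For $i>0$ the group $H^i(P;\Z)$ is an $\F_p$-vector space, of dimension $h_i$ say. We have $h_1=0$ and $h_i+h_{i+1}=\binom{i+r-1}{i}$. So for $i\geq2$, $h_i$ is a polynomial in $r$ of degree $i-1$ with positive leading coefficient. By universal coefficients, the logarithm to base $p$ of the denominator in \eqref{eq-lower} is $O(r^{n-2})$. That of the numerator is at least $h_n$, and at least $h_{n+1}$ if $A$ has $p$-torsion. For large $r$ this contradicts \eqref{eq-bound}, unless $n=2$ and $A$ has no $p$-torsion.

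In the remaining case $X=K(A,2)$ and $A$ has a summand $\Z$. Taking $P=\Z/p^b$ gives $|[BP,X]|\geq p^b$ for every $b$, which again contradicts \eqref{eq-bound}.
\end{proof}

In particular, no Eilenberg--MacLane space $K(A,n)$ with $A\neq0$ and $n\geq2$ has a finite model. The conditions obtained in this paper are necessary ones, and we do not claim that they characterize the classifying spaces of finite monoids.

\end{document}
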